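\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\OO}{\mathbb{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Div}{div}

\title{Entire Minimal Graphs with Unbounded Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For every $n\geq 24$ we construct an entire minimal graph over $\RR^n$ whose
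second fundamental form is unbounded and whose in-radius has infimum zero.
Horizontal translates of this graph converge, without rescaling, to a singular
cone. The in-radius of an entire minimal graph can decay at most polynomially,
and our examples show that the optimal exponent has order $n$.
\end{abstract}

\maketitle

\section{Introduction}

A Heinz-type estimate controls the curvature of a minimal graph by the size of
its domain alone. Heinz \cite{Hei52} proved such an estimate over discs in the
plane, and Simon \cite{Sim76} showed that it holds over balls in $\RR^n$ for all
$n\leq7$. Recently Reznikov \cite{Rez26} used a chord-arc estimate to prove that
a curvature bound on a graph gives a lower bound on its in-radius, and obtained
from this a Heinz-type estimate for the in-radius when $n\leq7$.

For $n\geq8$ these estimates cannot hold as stated, since they would force
entire minimal graphs to be flat, and Bombieri, De Giorgi and Giusti
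\cite{BDG69} found one that is not. Their graph, and the further examples of
Simon \cite{Sim89}, are nevertheless well behaved at infinity: the curvature is
bounded, so a ball of fixed radius rolls freely on either side. This leaves a
qualitative form of the question. Does every entire minimal graph have bounded
curvature, and hence a tubular neighborhood of fixed width?

We show that the answer is no, and we find the order of magnitude of the worst
possible rate of degeneration.

Points of $\RR^n\times\RR$ are written $X=(x,t)$. An entire minimal graph is
the graph $\Sigma$ of a smooth solution $u:\RR^n\to\RR$ of
\begin{equation}\label{eq-mse}
  (1+|\nabla u|^2)\Delta u-\nabla^2u(\nabla u,\nabla u)=0 .
\end{equation}
We write $A$ for its second fundamental form. Once a side of $\Sigma$ is chosen,
the in-radius $r_*(X)$ is the supremum of the radii of the open balls that are
tangent to $\Sigma$ at $X$ on that side and do not meet $\Sigma$. Such a ball
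bounds the principal curvatures from one side, and these sum to zero. So for
either side
\begin{equation}\label{eq-radius-curvature}
  |A|(X)\leq n\,r_*(X)^{-1}.
\end{equation}
Finally, $\mathbf S\subset\RR^{16}$ denotes the Simons cone over
$S^7\times S^7$.

\begin{theorem}[Curvature blow-up]\label{thm-main}
Let $n\geq24$ and set
\[
  \theta_n:=\frac{20\lfloor n/8\rfloor-57}{39}>0 .
\]
There are an entire minimal graph $\Sigma\subset\RR^{n+1}$ and a nonzero vector
$e\in\RR^n$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item For every large $L$ there is a point $X_L\in\Sigma$ within distance $1$
of $(Le,0)$ such that, for both sides of $\Sigma$,
\[
  |A|(X_L)\geq cL^{\theta_n},\qquad r_*(X_L)\leq CL^{-\theta_n}.
\]
\item As $L\to\infty$, the translates $\Sigma-(Le,0)$ converge as
area-minimizing boundaries to a rotated copy of $\mathbf S\times\RR^{n-15}$.
\end{enumerate}
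\end{theorem}

The rate in (i) cannot be improved to a superpolynomial one, and the phenomenon
does not occur in the first dimension in which the Bernstein theorem fails.
Both facts follow quickly from known estimates.

\begin{theorem}[In-radius bound]\label{thm-lower}
For every entire minimal graph $\Sigma\subset\RR^{n+1}$ there is $c_\Sigma>0$
such that, for both sides and all $X=(x,t)\in\Sigma$,
\[
  r_*(X)\geq c_\Sigma(1+|X|)^{1-n}.
\]
If $n=8$, then $r_*(X)\geq c_\Sigma(1+|x|)$.
\end{theorem}

Thus for $n\geq24$ the best exponent $\theta$ in a bound
$r_*\geq c_\Sigma(1+|X|)^{-\theta}$ valid for all entire minimal graphs lies
between $\theta_n\sim5n/78$ and $n-1$.

To prove Theorem~\ref{thm-main} we take $n=8d$, regard $x_1,\dots,x_d\in\RR^8$
as octonions, and construct a solution of \eqref{eq-mse} whose zero set is the
cone $\{\re(x_1x_2\cdots x_d)=0\}$. The gradient of the solution vanishes along
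the singular set of this cone, which is unbounded. We show that the gradient is
already of unit size at a distance from the singular set that tends to zero at
infinity. The graph is trapped between two barriers. Each is the sum of the same
Jacobi field, which we never compute, and plus or minus one explicit function.
That function is a strict supersolution of the full nonlinear equation, and it
takes over wherever the linear approximation fails.

\begin{remark}
We do not know whether unbounded curvature occurs for $9\leq n\leq23$. Also,
the first bound in Theorem~\ref{thm-lower} is in terms of $|X|$, not $|x|$. It
does not address the question of whether $u$ has polynomial growth.
\end{remark}

\subsection*{Organization}
Section~\ref{sec-cones} introduces the cones and their Jacobi field, and
Section~\ref{sec-barriers} constructs the barriers. Theorem~\ref{thm-main} is
proved in Section~\ref{sec-blowup} and Theorem~\ref{thm-lower} in
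Section~\ref{sec-radius}. Appendix~\ref{sec-app} contains a symmetry lemma for
the Dirichlet problem.

\subsection*{Related work}
The scheme of solving Dirichlet problems with odd data between a pair of
barriers is that of \cite{BDG69}. It was revisited by Mooney and Yang
\cite{MY24} for anisotropic functionals. In those papers and in the examples of
\cite{Sim89}, the cross-section of the cylinder at infinity has an isolated
singularity. The role of the Jacobi field that is linear in the height was made
clear in \cite{Sim89}. Controlling a minimal hypersurface near the singular set
of a cone by a supersolution that is more singular than the Jacobi fields is an
idea used by Sz\'ekelyhidi \cite{Sze21} and by Edelen and Sz\'ekelyhidi
\cite{ES24}.

For $d=3$ our cone is a known minimal cubic cone, see \cite{NTV14}. The
polynomial algebra in Appendix~\ref{sec-app} is a Laplacian algebra in the sense
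of Mendes and Radeschi \cite{MR20}, and Cui \cite{Cui26} studies subcalibrations
of minimal cones by means of such algebras. We make no claim of novelty for the
cones themselves. Bounded curvature is a hypothesis in the chord-arc estimate of
\cite{Rez26} and in the unboundedness theorem of Aryan and McWeeney
\cite{AM26}. Theorem~\ref{thm-main} shows that this hypothesis is not automatic
even for entire minimal graphs.

The letters $c$ and $C$ stand for positive constants that depend only on $n$
and need not be the same at each occurrence. Any other dependence is shown by a
subscript.

\section{A Family of Minimal Cones}\label{sec-cones}

In this section we compute the mean curvature of the hypersurfaces that will
serve as barriers, and we find a positive solution of the linearized equation.
Until Section~\ref{sec-radius} we fix $d\geq3$ and $n=8d$, and identify $\RR^n$
with $\OO^d$. Set
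\[
  P(x):=\re\bigl((\cdots((x_1x_2)x_3)\cdots)x_d\bigr),\qquad
  \mathbf C:=\{P=0\},\qquad E:=\{P>0\}.
\]
The reflection $\iota(x):=(-x_1,x_2,\dots,x_d)$ changes the sign of $P$. We
write $r_i=|x_i|$ and $R=|x|$, and where all $r_i>0$ we put
\[
  \Pi:=r_1\cdots r_d,\qquad \sigma:=\frac{P}{\Pi},\qquad
  \Lambda:=\sum_ir_i^{-2},\qquad \Lambda_2:=\sum_ir_i^{-4}.
\]
By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq-lambda}
  \Lambda\geq d^2R^{-2}\geq d^2|X|^{-2}.
\end{equation}
The symbol $\nabla$ denotes the derivative in $x$, while $D$ and $\Delta$ are
the derivative and the Laplacian of $\RR^{n+1}$. We call a function
\emph{radial} if it depends only on $r_1,\dots,r_d$ and $t$.

Left and right multiplication by a unit octonion are orthogonal maps. Hence $P$
is a linear function of $x_i$ whose gradient has length $\prod_{j\neq i}r_j$.
In other words, as a function of $x_i$ we have $\sigma=\langle x_i,v\rangle/r_i$
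for a unit vector $v\in\RR^8$. Summing over $i$ gives $|\sigma|\leq1$ and
\begin{equation}\label{eq-sigma}
  \nabla\sigma\cdot\nabla r_i=0,\qquad
  |\nabla\sigma|^2=\Lambda(1-\sigma^2),\qquad
  \Delta\sigma=-7\Lambda\sigma .
\end{equation}
Our barriers have the form $\{\sigma=g\}$ with $g$ radial. Define
\begin{align}
  \cL g&:=\Delta g-\frac{\nabla\Lambda\cdot\nabla g}{2\Lambda}+6\Lambda g,
  \notag\\
  \cN[g]&:=(1-g^2)\Lambda\,\cL g+|Dg|^2(\Delta g+7\Lambda g)-D^2g(Dg,Dg).
  \label{eq-N}
\end{align}

\begin{proposition}\label{prop-touch}
Let $g$ be smooth and radial near a point $X_0$ where all $r_i>0$, and let
$G=\sigma-g$. Assume that $G(X_0)=0$, and that $|g(X_0)|<1$ or $Dg(X_0)\neq0$.
Let $M$ be a smooth minimal hypersurface through $X_0$. If $G\geq0$ on $M$ near
$X_0$, then $\cN[g](X_0)\leq0$. If $G\leq0$ on $M$ near $X_0$, then
$\cN[g](X_0)\geq0$.
\end{proposition}
\begin{proof}
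By \eqref{eq-sigma}, $|DG|^2=\Lambda(1-\sigma^2)+|Dg|^2$, which is positive at
$X_0$. Also $\Delta G=-7\Lambda\sigma-\Delta g$ and
\[
  D^2G(DG,DG)=\tfrac12DG\cdot D|DG|^2
  =-\Lambda^2\sigma(1-\sigma^2)-\tfrac12(1-\sigma^2)\nabla\Lambda\cdot\nabla g
  -D^2g(Dg,Dg).
\]
At $X_0$ we have $\sigma=g$, so $D^2G(DG,DG)-|DG|^2\Delta G=\cN[g]$ there. In
both cases $X_0$ is a critical point of $G|_M$, so $\nu=DG/|DG|$ is normal to
$M$ at $X_0$. Since $M$ is minimal,
\[
  \Delta_MG=\Delta G-D^2G(\nu,\nu)=-|DG|^{-2}\cN[g]\quad\text{at }X_0,
\]
and the second derivative test gives the claim.
\end{proof}

Thus $\cL$ is the Jacobi operator of $\mathbf C\times\RR$, written for
variations of $\sigma$. We will need its action on monomials. For
$h=\alpha\log\Pi-b\log R$ we have
\[
  \Delta h=6\alpha\Lambda-\frac{b(n-2)}{R^2},\qquad
  |\nabla h|^2=\alpha^2\Lambda-\frac{2\alpha bd-b^2}{R^2},\qquad
  \frac{\nabla\Lambda\cdot\nabla h}{2\Lambda}
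  =-\alpha\frac{\Lambda_2}{\Lambda}+\frac b{R^2},
\]
and therefore
\begin{equation}\label{eq-monomial}
  \frac{\cL(\Pi^{-\alpha}R^b)}{\Pi^{-\alpha}R^b}
  =(\alpha^2-6\alpha+6)\Lambda-\alpha\frac{\Lambda_2}{\Lambda}
  +\frac{b(n-1-2\alpha d+b)}{R^2}.
\end{equation}

\begin{proposition}[Jacobi field]\label{prop-J}
There are a number $k\in[10d/9,\,4d/3]$ and a smooth positive function $J$ of
$(r_1,\dots,r_d)\in(0,\infty)^d$, homogeneous of degree $-k$, such that
\[
  \cL J=0,\qquad J\leq\Pi^{-4/3}R^{4d/3-k},\qquad
  |\nabla^jJ|\leq C\Lambda^{j/2}J\quad(j=1,2).
\]
\end{proposition}
\begin{proof}
On functions of $r\in(0,\infty)^d$ we have
$\cL f=\omega^{-1}\Div_r(\omega\nabla_rf)+6\Lambda f$, where
$\omega=\Lambda^{-1/2}\Pi^7$ is homogeneous of degree $7d+1$. Let $S$ be the
part of the unit sphere in $(0,\infty)^d$, and let
$\cL_S\psi=\omega^{-1}\Div_S(\omega\nabla_S\psi)+6\Lambda\psi$. In polar
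coordinates,
\begin{equation}\label{eq-polar}
  \cL(R^{-\kappa}\psi)=R^{-\kappa-2}\bigl(\cL_S\psi-m(\kappa)\psi\bigr),
  \qquad m(\kappa):=\kappa(n-1-\kappa).
\end{equation}
Let $E_j$ be the normalized elementary symmetric means of the numbers
$r_i^{-2}$. Newton's inequalities give $E_2/E_1\geq E_d/E_{d-1}$, which reads
$\Lambda-\Lambda_2/\Lambda\geq d(d-1)R^{-2}$. We apply \eqref{eq-monomial} with
$b=0$ and $\alpha=1,\,4/3$. Since $m(d)+d(d-1)=d(n-2)$, we get on $S$
\begin{equation}\label{eq-subsuper}
  \cL_S\Pi^{-1}\geq d(n-2)\Pi^{-1},\qquad
  \cL_S\Pi^{-4/3}\leq\bigl(m(4d/3)-\tfrac29\Lambda\bigr)\Pi^{-4/3}.
\end{equation}

Exhaust $S$ by an increasing sequence of smooth, connected, relatively compact
domains. Let $\psi_j>0$ be their first Dirichlet eigenfunctions, so that
$\cL_S\psi_j=\mu_j\psi_j$ with $\mu_j$ nondecreasing. Normalize them by
$\max\psi_j\Pi^{4/3}=1$. At a point where this maximum is attained,
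\eqref{eq-subsuper} gives
\[
  \mu_1\leq\mu_j\leq m(4d/3)-\tfrac29\Lambda .
\]
Hence $\mu_j\to\mu\leq m(4d/3)$. Moreover the maximum points stay in a compact
subset of $S$, because the sublevel sets of $\Lambda$ in $S$ are compact. By
interior estimates and the Harnack inequality, a subsequence of $\psi_j$
converges to a function $\psi$ with $\cL_S\psi=\mu\psi$ and
$0<\psi\leq\Pi^{-4/3}$.

We claim that $\mu\geq d(n-2)$. For small $\delta>0$ let
$f=\Pi^{-1}-\delta\Pi^{-4/3}$. The set $\{f\geq0\}$ is compact in $S$, so
$f/\psi$ attains a positive maximum. At the maximum point $\cL_Sf\leq\mu f$,
and \eqref{eq-subsuper} yields
\[
  \bigl(d(n-2)-\mu\bigr)f\leq\delta\bigl(C-\tfrac29\Lambda\bigr)\Pi^{-4/3}.
\]
If $\mu<d(n-2)$, the left side is positive, so the point lies in a compact set
that does not depend on $\delta$. Letting $\delta\to0$ gives a contradiction.

Finally, $m(10d/9)=\frac{620}{81}d^2-\frac{10}9d\leq8d^2-2d=d(n-2)$ for
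$d\geq3$. So $m(k)=\mu$ for some $k\in[10d/9,4d/3]$, and by \eqref{eq-polar} we
may take $J=R^{-k}\psi$. The derivative bounds follow from the Harnack
inequality and the Schauder estimates on balls of radius $\frac12\min_ir_i$.
This radius is comparable to $\Lambda^{-1/2}$, and after rescaling by it the
coefficients of $\cL$ are uniformly smooth.
\end{proof}

\section{Barriers}\label{sec-barriers}

Far from the origin, the graph we are looking for will be close to
$\{\sigma=\eps tJ\}$. This description breaks down near the singular set of
$\mathbf C$ and at large heights. We first give a supersolution that is valid
in these regions too, and then perturb it by the Jacobi field. Throughout the
section $t>0$ and all $r_i>0$.

\subsection*{An explicit supersolution}
With $k$ as in Proposition~\ref{prop-J}, set $b:=8d/3-2k\in[0,4d/9]$ and
\[
  \Theta:=\Pi^{-8/3}R^b,\qquad Z:=|X|\,\Theta^{1/2},\qquad K:=t|X|\Theta .
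\]
The function $\Theta$ is homogeneous of degree $-2k$, and
\begin{equation}\label{eq-sizes}
  J\leq\Theta^{1/2}=\frac Z{|X|},\qquad K=\frac t{|X|}Z^2 .
\end{equation}

\begin{lemma}\label{lem-K}
Wherever $K\leq1$ we have $\cN[K]<-\frac18(1-K^2)\Lambda^2K$.
\end{lemma}
\begin{proof}
We start with the term $\cL K$. We have $\Delta(t|X|)=(n+2)t/|X|$ and
$\nabla(t|X|)=tx/|X|$, while $x\cdot\nabla\Lambda=-2\Lambda$ and
$x\cdot\nabla\Theta=-2k\Theta$. The product rule and \eqref{eq-monomial} give
\[
  \frac{\cL K}{K}=-\frac{26}9\Lambda-\frac83\frac{\Lambda_2}\Lambda
  +\frac{b(8d/3-1+b)}{R^2}+\frac{n+3-4k}{|X|^2}.
\]
Here $b(8d/3-1+b)\leq\frac{112}{81}d^2-\frac49d$ and
$0<n+3-4k\leq\frac{32}9d+3$. For $d\geq3$ the sum of these two bounds is at
most $\frac{223}{81}d^2$. So by \eqref{eq-lambda},
\begin{equation}\label{eq-LK}
  \cL K\leq\Bigl(-\frac{234}{81}+\frac{223}{81}\Bigr)\Lambda K
  \leq-\frac18\Lambda K .
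\end{equation}

For the other terms in \eqref{eq-N}, write
\[
  f:=\log K=\log t+\log|X|+b\log R-\tfrac83\log\Pi .
\]
Then $\partial_tf>0$, so $v=Df/|Df|$ is defined, and
\[
  |DK|^2(\Delta K+7\Lambda K)-D^2K(DK,DK)
  =K^3|Df|^2\bigl(\operatorname{tr}_{v^\perp}D^2f+7\Lambda\bigr).
\]
The Hessian of $\log t$ is nonpositive, and those of $\log|X|$ and $\log R$ are
at most $R^{-2}$ times the identity. The $x_i$-component of $v$ is parallel to
$x_i$, so $D^2\log r_i(v,v)\leq0$. This gives
$\operatorname{tr}_{v^\perp}D^2\log\Pi\geq\Delta\log\Pi=6\Lambda$. Since
$n(1+b)\leq8d+\frac{32}9d^2\leq\frac{56}9d^2$, we conclude that
\[
  \operatorname{tr}_{v^\perp}D^2f+7\Lambda
  \leq\frac{n(1+b)}{R^2}-16\Lambda+7\Lambda
  \leq\Bigl(\frac{56}9-9\Bigr)\Lambda<0 .
\]
Together with \eqref{eq-LK} this proves the lemma.
\end{proof}

\subsection*{Adding the Jacobi field}
Fix a smooth function $\chi:\RR\to[0,1]$ that equals $1$ on $(-\infty,1/4]$
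and $0$ on $[1/2,\infty)$. For $\eps>0$ define
\begin{equation}\label{eq-g}
  g_\pm:=\eps\,t\,\chi(Z)J\pm K .
\end{equation}

\begin{lemma}\label{lem-barriers}
If $\eps\in(0,1/2)$ is small enough, depending only on $n$, then the following
hold.
\begin{enumerate}[label=(\roman*)]
\item $\cN[g_+]<0$ wherever $|g_+|\leq1$, and $\cN[g_-]>0$ wherever
$|g_-|\leq1$.
\item $\partial_tg_+>0$, and $K\leq g_+\leq K+\eps t/|X|$.
\item $g_-\leq g_+$ and $g_-\leq\eps$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{eq-sizes} we have $0\leq t\chi(Z)J\leq t/|X|$. This gives (iii) and
the two-sided bound in (ii). Since $\partial_tZ=tZ/|X|^2$,
\[
  \partial_tg_+\geq\frac Kt-C\eps JZ\geq(1-C\eps)\frac{Z^2}{|X|}>0 .
\]

It remains to prove (i). The operator $\cN$ is odd. Where $Z\geq1/2$, the
functions $g_\pm$ agree with $\pm K$ to second order, and
Lemma~\ref{lem-K} applies. So assume $Z\leq1/2$. Then $K\leq1/4$, and
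Lemma~\ref{lem-K} gives
\begin{equation}\label{eq-margin}
  \cN[K]\leq-\tfrac1{10}\Lambda^2K .
\end{equation}
Put $w=t\chi(Z)J$ and $B=Z/|X|$. Both $w$ and $K$ have the form $tH$, where $H$
depends on $t$ only through $|X|$. By Proposition~\ref{prop-J},
\eqref{eq-lambda} and \eqref{eq-sizes}, in both cases
\[
  |D^jH|\leq CB\Lambda^{j/2}\quad(j=0,1,2),\qquad|\partial_tH|\leq CBt\Lambda .
\]
Using $t\leq|X|$ and $1\leq|X|\Lambda^{1/2}$, we find that $g=w$ and $g=K$ both
satisfy
\begin{equation}\label{eq-derivatives}
\begin{gathered}
  |\nabla^jg|\leq CBt\Lambda^{j/2}\quad(j=0,1,2),\qquad
  |\partial_t^2g|\leq CBt\Lambda,\\
  |\partial_tg|\leq CB|X|\Lambda^{1/2},\qquad
  |\nabla\partial_tg|\leq CB|X|\Lambda .
\end{gathered}
\end{equation}
Now $\cN[g]=\Lambda\cL g+\cQ[g]$, where
\[
  \cQ[g]=-g^2\Lambda\cL g+|Dg|^2(\Delta g+7\Lambda g)-D^2g(Dg,Dg)
\]
is a homogeneous cubic in $g$ and its derivatives. Each monomial in $\cQ$
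contains an even number of $t$-derivatives. So at least one of its three factors
is estimated by the first line of \eqref{eq-derivatives}. Expanding the cubic,
we obtain
\[
  \bigl|\cQ[\eps w\pm K]-\cQ[\pm K]\bigr|\leq C\eps B^3t|X|^2\Lambda^2
  =C\eps Z\Lambda^2K\leq C\eps\Lambda^2K .
\]
Next, $\cL w=t\cL J=0$ where $Z\leq1/4$. Where $1/4\leq Z\leq1/2$,
\eqref{eq-derivatives} gives $|\cL w|\leq CBt\Lambda\leq C\Lambda K$. Therefore
\[
  \bigl|\cN[g_\pm]\mp\cN[K]\bigr|\leq C\eps\Lambda^2K ,
\]
and (i) follows from \eqref{eq-margin} once $\eps$ is small.
\end{proof}

We fix such an $\eps$. For $x\in E$, the function $g_+(x,\cdot)$ increases from
$0$ to $\infty$. So there is a unique $\underline u(x)>0$ with
\begin{equation}\label{eq-ubar}
  g_+(x,\underline u(x))=\sigma(x),
\end{equation}
and $\underline u$ is smooth on $E$. Since $g_+\geq t^2\Theta$, we have
$\underline u^2\leq\sigma/\Theta=P\,\Pi^{5/3}R^{-b}$. The right side is
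homogeneous of degree $2k>0$ and tends to zero at every point of $\partial E$.
We extend $\underline u$ to $\RR^n$ by $\underline u=0$ on $\mathbf C$ and
$\underline u\circ\iota=-\underline u$. The extension is continuous and depends
only on $r_1,\dots,r_d$ and $P$.

\section{Curvature Blow-Up}\label{sec-blowup}

We now pass from the barriers to an entire graph, and then read off its
behavior near the singular set of $\mathbf C$. We use the standard theory of
perimeter-minimizing sets \cite{Giu84}: subgraphs of solutions of \eqref{eq-mse}
are minimizing, minimizing sets satisfy compactness and density estimates, and
they have tangent cones at infinity. We also use Simon's strict maximum
principle \cite{Sim87} in the following form.
\begin{quote}
If $U_1\subset U_2$ are perimeter-minimizing cones with the same vertex and with
nonempty boundaries, then $U_1=U_2$.
\end{quote}

\subsection*{The entire solution}
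For each integer $\rho\geq1$, let $u_\rho$ be the solution of \eqref{eq-mse} in
$B_\rho\subset\RR^n$ with boundary values $\underline u$. By
Lemma~\ref{lem-symmetry},
\begin{equation}\label{eq-zero}
  u_\rho\circ\iota=-u_\rho,\qquad u_\rho=0\ \text{ on }\mathbf C\cap
  \overline{B_\rho}.
\end{equation}
Define the open set
\[
  V:=\Bigl\{x\in E:\ \sigma<\frac{\eps^2J^2}{8\Theta},\quad
  4R\Theta<\eps J\Bigr\}.
\]

\begin{lemma}\label{lem-trap}
We have $u_\rho\geq\underline u$ on $E\cap B_\rho$, and
$u_\rho\leq\eps J/(4\Theta)$ on $V\cap B_\rho$.
\end{lemma}
\begin{proof}
By \eqref{eq-zero}, $\underline u-u_\rho$ vanishes on
$\partial(E\cap B_\rho)$. Suppose that it has a positive maximum $s$ at
$x_0\in E\cap B_\rho$. Since $g_+$ is increasing in $t$, we have
$\sigma-g_+\leq0$ on the graph of $u_\rho+s$ over $E\cap B_\rho$, with equality
over $x_0$. Proposition~\ref{prop-touch} gives $\cN[g_+]\geq0$ at that point,
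contrary to Lemma~\ref{lem-barriers}. This proves the first inequality.

For the second, let
\[
  \mathcal U:=\{(x,t):\ x\in E\cap\overline{B_\rho},\ t>0,\
  \sigma(x)\leq g_-(x,t)\}.
\]
We claim that $u_\rho(x)\leq t$ on $\mathcal U$. Suppose instead that
$s:=\sup_{\mathcal U}(u_\rho(x)-t)>0$. A maximizing sequence is bounded, and we
let $X_0=(x_0,t_0)$ be a limit point of it. Then $u_\rho(x_0)\geq s$, so
$x_0\in E$ by \eqref{eq-zero}. Since $g_-(x_0,0)=0<\sigma(x_0)$, we have
$t_0>0$ and $X_0\in\mathcal U$. On $\mathcal U$ we have $\sigma\leq g_+$, that
is, $t\geq\underline u(x)$. Hence $x_0\notin\partial B_\rho$.

Points strictly below the graph of $u_\rho-s$ are not in $\mathcal U$. By
continuity, $\sigma-g_-\geq0$ on this graph near $X_0$, with equality at $X_0$.
As $0<g_-(X_0)<1$, Proposition~\ref{prop-touch} gives $\cN[g_-](X_0)\leq0$.
This contradicts Lemma~\ref{lem-barriers} and proves the claim.

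Now let $x\in V\cap B_\rho$ and $t=\eps J/(4\Theta)$. Then
$|X|\Theta\leq(R+t)\Theta\leq\eps J/2$. By \eqref{eq-sizes} this implies
$Z\leq\eps/2$, so $\chi(Z)=1$ and
\[
  g_-(x,t)=t\bigl(\eps J-|X|\Theta\bigr)\geq\frac{\eps^2J^2}{8\Theta}>\sigma(x).
\]
Thus $(x,t)\in\mathcal U$, and $u_\rho(x)\leq t$.
\end{proof}

The upper bound holds only on $V$, but this is enough to bound the solutions
everywhere.

\begin{proposition}\label{prop-entire}
There is an entire solution $u$ of \eqref{eq-mse} with $u\circ\iota=-u$,
$u=0$ on $\mathbf C$, and $u\geq\underline u$ on $E$.
\end{proposition}
\begin{proof}
We first show that $E\times\RR$ minimizes perimeter. For fixed $x\in E$ and
$T>0$, homogeneity gives $g_+(\rho x,\rho T)=O(\rho^{1-k})$ as $\rho\to\infty$.
So $\rho^{-1}\underline u(\rho x)\to\infty$. By Lemma~\ref{lem-trap} and
\eqref{eq-zero}, the subgraphs of $\rho^{-1}u_\rho(\rho\,\cdot)$ converge to
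$E\times\RR$ in $B_1\times\RR$. Hence $E\times\RR$ is minimizing in
$B_1\times\RR$, and by scaling in all of $\RR^{n+1}$.

Next we show that the functions $u_\rho$ are locally uniformly bounded. If not,
by \eqref{eq-zero} there are $\rho_j\to\infty$ and a bounded sequence $x^j$ with
$u_{\rho_j}(x^j)\to+\infty$. A subsequence of the sets
\[
  \{(x,t):\ t<u_{\rho_j}(x)-u_{\rho_j}(x^j)\}
\]
converges to a minimizing set $U\subset\RR^{n+1}$, and $\partial U$ is nonempty
by the density estimates. We have $u_{\rho_j}\leq0$ outside $E$, and
$u_{\rho_j}$ is bounded above at each point of $V$. Therefore
$U\subset(E\setminus V)\times\RR$.

The function $J^2/\Theta$ is homogeneous of degree $0$, and $R\Theta/J$ is
homogeneous of degree $1-k<0$. So as $\lambda\to\infty$, the sets
$\lambda^{-1}V$ increase to the nonempty open cone
\[
  V_\infty=\{x\in E:\ \sigma<\eps^2J^2/(8\Theta)\}.
\]
A tangent cone at infinity of $U$ is then a minimizing cone with nonempty
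boundary contained in $(E\setminus V_\infty)\times\RR$. By the strict maximum
principle it equals $E\times\RR$, which is a contradiction.

By the interior gradient estimate \cite{BDM69} and elliptic regularity, a
subsequence of $u_\rho$ converges smoothly on compact sets to an entire solution
$u$. Its properties follow from \eqref{eq-zero} and Lemma~\ref{lem-trap}.
\end{proof}

\subsection*{Behavior along the singular set}
Let $e:=(0,0,1,\dots,1)\in\OO^d$ and
\[
  \theta:=\frac{6k-19}{13}\geq\frac{20d-57}{39}=\theta_n>0 .
\]

\begin{theorem}[Curvature Blow-Up, Theorem~\ref{thm-main}]
The graph $\Sigma$ of the function $u$ from Proposition~\ref{prop-entire}
satisfies (i) and (ii) of Theorem~\ref{thm-main}.
\end{theorem}
\begin{proof}
Let $L\geq1$. The function $u$ vanishes on the subspaces $\{x_1=0\}$ and
$\{x_2=0\}$. Both contain $Le$, and together they span $\RR^n$. So $u(Le)=0$
and $\nabla u(Le)=0$.

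For real $s\in(0,1]$ let $x(s)=(s,s,L,\dots,L)$. At this point $\sigma=1$ and
$\Theta\leq Cs^{-16/3}L^{16/3-2k}$. By Lemma~\ref{lem-barriers},
\[
  g_+(x(s),s)\leq Cs^{-13/3}L^{19/3-2k}+\frac\eps L
  \leq C(sL^\theta)^{-13/3}+\frac12 .
\]
Take $s=C_0L^{-\theta}$, with $C_0$ so large that the right side is less than
$1$, and let $L$ be so large that $s\leq1/2$. By \eqref{eq-ubar},
$u(x(s))\geq\underline u(x(s))>s$.

The segment from $Le$ to $x(s)$ has length $\sqrt2\,s$, so it contains a first
point where $|\nabla u|=1/2$. The part of the segment before this point lifts to
a curve in $\Sigma$ that starts at $(Le,0)$ and has length at most $2s$. The
normals at the two ends of this curve make the angle $\arctan(1/2)$. Hence the
curve contains a point $X_L$ with $|A|(X_L)\geq c/s\geq cL^{\theta_n}$. With
\eqref{eq-radius-curvature}, this proves (i).

For (ii), fix $T>0$ and $y\in\OO^d$ with $\re(y_1y_2)>0$. As $L\to\infty$,
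\[
  \sigma(Le+y)\to\frac{\re(y_1y_2)}{|y_1||y_2|}>0,\qquad
  g_+(Le+y,T)=O\bigl(L^{-13\theta/3}+L^{-1}\bigr)\to0 .
\]
So $u(Le+y)\geq\underline u(Le+y)>T$ for large $L$. Thus $u(Le+y)\to+\infty$
when $\re(y_1y_2)>0$. Since $\iota$ fixes $e$, also $u(Le+y)\to-\infty$ when
$\re(y_1y_2)<0$. The translated subgraphs therefore converge in $L^1_{loc}$ to
$\{\re(y_1y_2)>0\}\times\RR^{n-15}$. The quadratic form $\re(y_1y_2)$ on
$\RR^{16}$ has eigenvalues $\pm\frac12$, each of multiplicity $8$, so its zero
set is a rotated copy of $\mathbf S$.
\end{proof}

This proves Theorem~\ref{thm-main} when $n$ is a multiple of $8$. For the other
$n\geq24$, take $d=\lfloor n/8\rfloor$ and let $u$ be independent of the
remaining variables.

\section{In-Radius Bound}\label{sec-radius}

Now let $\Sigma\subset\RR^{n+1}$ be any entire minimal graph, and put
$W=\sqrt{1+|\nabla u|^2}$. We use three known estimates. First, $1/W$ is
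positive and superharmonic on $\Sigma$. The weak Harnack inequality of Bombieri
and Giusti \cite{BG72} gives, for $X\in\Sigma$ and $r>0$,
\begin{equation}\label{eq-BG}
  r^{-n}\int_{\Sigma\cap B_r(X)}W^{-1}\leq C\inf_{\Sigma\cap B_r(X)}W^{-1}.
\end{equation}
Second, Ecker and Huisken \cite{EH90} proved that
\begin{equation}\label{eq-EH}
  (|A|W)(X)\leq Cr^{-1}\sup_{\Sigma\cap B_r(X)}W .
\end{equation}
Third, if $X=(x,t)\in\Sigma$ and $|A|\leq\kappa$ over $B_\rho(x)\subset\RR^n$,
then Reznikov's in-radius bound \cite[Theorem~1.2]{Rez26} gives
\begin{equation}\label{eq-Rez}
  r_*(X)^{-1}\leq C\kappa+4\rho^{-1}.
\end{equation}
That theorem concerns the part of $\Sigma$ over $B_\rho(x)$. A tangent ball at
$X$ of radius at most $\rho/4$ lies over $B_\rho(x)$, so the bound holds for
$\Sigma$ as well.

\begin{proof}[Proof of Theorem~\ref{thm-lower}]
After a vertical translation, $0\in\Sigma$. Applying \eqref{eq-BG} at the
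origin gives $W\leq C_\Sigma r^n$ on $\Sigma\cap B_r(0)$ for $r\geq1$. Let
$X=(x,t)\in\Sigma$ and $r=1+|X|$. By \eqref{eq-EH}, on $\Sigma\cap B_r(X)$ we
have $W\leq C_\Sigma r^n$ and $|A|\leq C_\Sigma r^{n-1}$. The gradient bound
shows that the graph over $B_\rho(x)$ stays in $B_r(X)$ for
$\rho=c_\Sigma r^{1-n}$. So \eqref{eq-Rez} gives
$r_*(X)^{-1}\leq C_\Sigma r^{n-1}$.

Now let $n=8$, and assume as we may that $u$ is not affine. By \eqref{eq-Rez}
it is enough to show that $|A|\leq C_\Sigma/(1+|x|)$. This is a standard
compactness argument in the setting of \cite{Sim89}. Suppose that
$X^j=(x^j,t_j)\in\Sigma$ satisfy $|x^j||A|(X^j)\to\infty$. Then
$|x^j|\to\infty$. Passing to a subsequence and replacing $u$ by $-u$ if needed,
we may assume $t_j\geq0$.

Let $U$ be the subgraph of $u$. Along a subsequence, $|x^j|^{-1}U$ converges to
a cylinder $F\times\RR$, where $F\subset\RR^8$ is a minimizing cone
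\cite[Chapter~17]{Giu84}. In this dimension $\partial F$ is smooth away from
the origin. The sets $|x^j|^{-1}(U-(0,t_j))$ are contained in $|x^j|^{-1}U$. So
they subconverge to a minimizing set $U'\subset F\times\RR$, and the images of
$X^j$ converge to a point $(\bar x,0)\in\partial U'$ with $|\bar x|=1$.

The curvature of the rescaled graphs blows up at these points. By
\eqref{eq-EH} and \eqref{eq-BG}, the integral of $W^{-1}$ over any bounded part
of them tends to zero. Hence $U'$ is invariant under vertical translations, and
$U'=F'\times\RR$ with $F'\subset F$ minimizing. By the theorem of Hardt and
Simon \cite{HS85}, either $F'=F$ or $\partial F'$ is smooth. In both cases
$\partial U'$ is smooth near $(\bar x,0)$. The regularity theory of minimizing
boundaries then makes the convergence smooth there, which is a contradiction.
\end{proof}

\appendix
\section{A Symmetry Lemma}\label{sec-app}

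Let $\cA$ be the algebra of polynomials on $\OO^d$ generated by
$r_1^2,\dots,r_d^2$ and $P$. The following lemma takes the place of a symmetry
group acting transitively on the common level sets of these polynomials. Recall
that the Dirichlet problem for \eqref{eq-mse} in a ball has a unique solution
for continuous boundary values, and that the solution is smooth up to the
boundary if the boundary values are smooth \cite{GT01}.

\begin{lemma}\label{lem-symmetry}
Let $\varphi$ be a continuous function on $\partial B_\rho$ that depends only
on $r_1,\dots,r_d$ and $P$, and satisfies $\varphi\circ\iota=-\varphi$. Then
the solution $u$ of \eqref{eq-mse} in $B_\rho$ with boundary values $\varphi$
satisfies $u\circ\iota=-u$ and vanishes on $\mathbf C$.
\end{lemma}
\begin{proof}
Uniqueness gives $u\circ\iota=-u$. For $x\in\mathbf C$, every element of $\cA$
takes the same value at $x$ and at $\iota(x)$. So it is enough to show that $u$
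is a uniform limit of elements of $\cA$. By the Stone--Weierstrass theorem and
the maximum principle, it is enough to show this for solutions whose boundary
values are given by some $q\in\cA$.

We have $\Delta P=0$, $\Delta r_i^2=16$, and
\[
  |\nabla P|^2=\sum_i\prod_{j\neq i}r_j^2,\qquad
  \nabla P\cdot\nabla r_i^2=2P,\qquad
  \nabla r_i^2\cdot\nabla r_j^2=4\delta_{ij}r_i^2 .
\]
Hence $\cA$ is closed under $\Delta$ and under
$(f,g)\mapsto\nabla f\cdot\nabla g$. It is therefore preserved by
\[
  \mathcal M(f):=(1+|\nabla f|^2)\Delta f-\tfrac12\nabla f\cdot\nabla|\nabla f|^2,
\]
which is the left side of \eqref{eq-mse}. Let $\cA^2$ and $\cA^0$ be the
closures of $\cA$ in $C^{2,1/2}(\overline{B_\rho})$ and
$C^{0,1/2}(\overline{B_\rho})$. Let $\cA^2_0\subset\cA^2$ consist of the
functions that vanish on $\partial B_\rho$. Then $\mathcal M$ is a smooth map
from $\cA^2$ to $\cA^0$.

The linear map $f\mapsto\Delta((\rho^2-R^2)f)$ preserves the
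finite-dimensional space of elements of $\cA$ of degree at most $\ell$. It is
injective by the maximum principle, hence surjective. With the Schauder
estimates, this shows that $\Delta:\cA^2_0\to\cA^0$ is an isomorphism. For
$f\in\cA^2$, the linearization $\mathcal M'(f):\cA^2_0\to\cA^0$ is uniformly
elliptic, has H\"older coefficients, and has no term of order zero. By the
method of continuity, starting from $\Delta$, it is an isomorphism too.

Let $u_s$ be the solution with boundary values $sq$, for $s\in[0,1]$. By the
implicit function theorem and uniqueness, $u_s$ is continuous in $s$ with values
in $C^{2,1/2}(\overline{B_\rho})$. So the set of $s$ with $u_s\in\cA^2$ is
closed, and it contains $0$. It is also open, by the implicit function theorem
for the map $(s,v)\mapsto\mathcal M(sq+v)$ from $\RR\times\cA^2_0$ to $\cA^0$,
together with uniqueness. Hence $u_1\in\cA^2$.
\end{proof}

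\end{document}
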